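\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{a4wide}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\supp}{supp}

\begin{document}

\title{Metric fixed point theorems for amenable semigroups\\ and nilpotent groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Karlsson proved that an isometric map of a space with a weak conical bicombing has an invariant metric functional. We show that the functional can be chosen to be invariant also under any left amenable semigroup of isometric maps that commutes with the given map and has bounded orbits. There is a corresponding inequality for nonexpansive maps. For nilpotent groups of isometries no assumption on the orbits is needed. The first result characterizes amenable groups, and among finitely generated linear or solvable groups the second characterizes the finite-by-nilpotent ones. The method also proves Lau's conjecture on weak$^*$ continuous nonexpansive actions of left amenable semigroups. In contrast, we construct two commuting isometric maps of a bounded convex set that have no common approximate fixed points.
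\end{abstract}

\section{Introduction}

The theorem of Markov and Kakutani passes from one continuous affine map of a compact convex set to a commuting family of them, and Day \cite{Da61} extended it to left amenable semigroups. Without compactness, even one isometry may have no fixed point. Karlsson \cite{K24} showed that a fixed point can nevertheless be found in the metric compactification. The purpose of this paper is to prove the analogues of the theorems of Markov--Kakutani and Day in his setting, and to determine how far they extend.

Let $(X,d)$ be a metric space with a base point $x_0$, and put $h_y(x)=d(x,y)-d(x_0,y)$. The closure $\overline X$ of $\{h_y:y\in X\}$ under pointwise convergence is compact. Its elements are the \emph{metric functionals}. An \emph{isometric embedding} is a map that preserves distances, and an \emph{isometry} is a surjective one. Isometries act on $\overline X$ by $(gh)(x)=h(g^{-1}x)-h(g^{-1}x_0)$. For a nonexpansive, that is $1$-Lipschitz, map $T$ we write $d_T=\inf_x d(x,Tx)$.

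A \emph{weak conical bicombing} assigns to each pair $x,y$ a constant speed geodesic $\sigma_{xy}:[0,1]\to X$ from $x$ to $y$ in such a way that
\[
d(\sigma_{xy}(t),\sigma_{xy'}(t))\le t\,d(y,y').
\]
Convex subsets of Banach spaces, CAT(0)-spaces and injective spaces all have one. A semigroup $S$ is \emph{left amenable} if there is a mean $m$ on $\ell^\infty(S)$ with $m_s f(ts)=m_sf(s)$ for all $f$ and $t$. Here the subscript indicates the variable that is averaged. Commutative semigroups are left amenable.

\begin{thm}\label{thm:A}
Let $X$ be a metric space with a weak conical bicombing. Let $S$ be a left amenable semigroup of nonexpansive maps of $X$ with a bounded orbit, and let $T$ be a nonexpansive map that commutes with the elements of $S$. Then there is an $h\in\overline X$ such that
\[
h(Tx)\le h(x)-d_T\qquad\text{and}\qquad h(sx)\le h(x)
\]
for all $x\in X$ and $s\in S$. Each of these inequalities is an equality when the map in it is an isometric embedding.
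\end{thm}

For trivial $S$, the inequality is due to Gaubert and Vigeral \cite{GV12} and the equality is the main theorem of \cite{K24}. Neither the maps nor their domains are required to be affine, and the bicombing need not be equivariant. For groups, the orbits may be unbounded in any number of directions:

\begin{thm}\label{thm:B}
Let $G$ be a nilpotent group acting by isometries on a metric space $X$ with a weak conical bicombing, and let $T\in G$. Then there is an $h\in\overline X$ such that
\[
gh=h\quad\text{for all }g\in G\qquad\text{and}\qquad h(Tx)=h(x)-d_T\quad\text{for all }x\in X.
\]
More generally, this holds if $G$ has an amenable normal subgroup $K$ with bounded orbits such that $G/K$ is locally nilpotent.
\end{thm}

Karlsson's theorem for an isometry is the case of a cyclic group. As far as we know, Theorem \ref{thm:B} is new already for two commuting isometries. For comparison, Adams and Ballmann \cite{AB98} treated amenable groups acting on proper CAT(0)-spaces, and Walsh \cite{W08} found finite orbits in the horofunction boundary of a nilpotent group with a word metric.

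The infinite dihedral group fixes no metric functional of the real line, so amenability alone is not enough. The next result shows that the hypotheses on the groups are the right ones.

\begin{thm}\label{thm:C}
\emph{(a)} Every non-amenable group acts by affine isometries on a bounded convex subset of a Banach space without fixing any metric functional of that set.

\emph{(b)} Let $G$ be finitely generated and either linear or virtually solvable. The conclusion of Theorem \ref{thm:B} holds for all isometric actions of $G$ on spaces with a weak conical bicombing, and all $T\in G$, if and only if $G$ has a finite normal subgroup with nilpotent quotient.
\end{thm}

Karlsson suggested looking for a Ryll-Nardzewski theorem for metric functionals. By Theorems \ref{thm:A} and \ref{thm:C}(a), such a statement for bounded convex sets holds precisely for the amenable groups.

\paragraph*{\textsc{Lau's conjecture}}

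The proof of Theorem \ref{thm:A} produces invariant means on $X$ for which all nonexpansive functions have small variance. In the presence of weak$^*$ compactness this yields fixed points in the usual sense. Recall that a semitopological semigroup $S$ is called left amenable if there is a left invariant mean on $\mathrm{LUC}(S)$, the space of bounded continuous functions $f$ for which $t\mapsto f(t\,\cdot)$ is norm continuous.

\begin{thm}\label{thm:Lau}
Let a left amenable semitopological semigroup act by nonexpansive maps on a nonempty weak$^*$ compact convex subset $C$ of a dual Banach space. Suppose that the action is jointly continuous for the weak$^*$ topology. Then there is a common fixed point, and the set of common fixed points is a nonexpansive retract of $C$.
\end{thm}

The existence of a fixed point is Lau's conjecture, which goes back to \cite{La76}. It was proved for commutative semigroups by Borzdy\'nski and Wi\'snicki \cite{BW14}, and recently for elementary amenable groups and finite semigroups by Borzdy\'nski \cite{Bo26}. It was also known when $C$ is norm separable (Lau and Zhang) or has the Radon--Nikod\'ym property (Wi\'snicki). See \cite{Bo26} for references; the general case is recorded there as open.

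\paragraph*{\textsc{Commuting nonexpansive maps}}

Guti\'errez and Nevanlinna \cite{GN24} posed the problem of finding a metric functional that is subinvariant for a commuting family of nonexpansive maps. They solved it for affine maps with zero minimal displacement, and under an asymptotic regularity assumption. Theorem \ref{thm:A} solves it for all bounded convex sets:

\begin{cor}
For every commuting family of nonexpansive self-maps of a nonempty bounded convex subset $C$ of a Banach space, there is an $h\in\overline C$ with $h(sx)\le h(x)$ for all $x\in C$ and all $s$ in the family.
\end{cor}

This would be immediate if the maps had common approximate fixed points, by an observation of Gromov recalled in \cite{K24}. Whether two commuting nonexpansive maps always have such points is an old question, see \cite{Wi03}. The answer is negative:

\begin{prop}\label{prop:example}
There are a nonempty bounded closed convex subset $C$ of a Banach space and commuting isometric embeddings $P,Q:C\to C$ such that $\|Px-Qx\|=1$ for all $x\in C$. In particular, every point is moved at least $1/2$ by one of the two maps.
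\end{prop}

\paragraph*{\textsc{Cocycles and operators}}

Applying Theorem \ref{thm:B} to the affine action $x\mapsto\pi(g)x+b(g)$, with $x_0=0$, extends the mean ergodic theorem of \cite{K24} for invertible isometries to several operators.

\begin{cor}
Let $\pi$ be a representation of a nilpotent group $G$ by linear isometries of a Banach space, let $b$ be a $1$-cocycle for $\pi$, and let $T\in G$. There is a metric functional $h$ such that $g\mapsto h(b(g))$ is a homomorphism $G\to\mathbb R$ whose value at $T$ is $-\inf_x\|\pi(T)x+b(T)-x\|$.
\end{cor}

Let $\mathrm{Pos}$ be the space of positive invertible operators of a Hilbert space with the Thompson metric, on which an invertible operator $g$ acts by $p\mapsto gpg^*$. This space has a weak conical bicombing and all its metric functionals are unbounded \cite{K24}. Hence:

\begin{cor}
Every commuting family, and every nilpotent group, of bounded invertible operators of a Hilbert space fixes a common unbounded metric functional of $\mathrm{Pos}$.
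\end{cor}

Two questions are not settled here. We do not know whether two commuting non-surjective isometric embeddings have a common invariant metric functional when both have unbounded orbits. Nor do we know whether Theorem \ref{thm:C}(b) holds for all finitely generated groups.

\section{Metric preliminaries}

In this section and in Sections \ref{sec:A} and \ref{sec:B}, $X$ has a weak conical bicombing. The translation number $\tau_T=\lim_n d(x,T^nx)/n$ of a nonexpansive map does not depend on $x$. We use the result of \cite{GV12} that
\begin{equation}\label{eq:GV}
\tau_T=d_T .
\end{equation}
It is stated there for complete spaces, but passing to the completion changes neither number.

A group $G$ of isometries fixes $h\in\overline X$ if and only if
\begin{equation}\label{eq:fixed}
h(gx)=h(x)+h(gx_0)\qquad\text{for all }g\in G,\ x\in X.
\end{equation}
In that case $g\mapsto h(gx_0)$ is a homomorphism, and $|h(gx_0)|\le\tau_g$ because $h$ is nonexpansive.

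The bicombing makes $X$ convex in the sense of Takahashi \cite{Ta70}:

\begin{lem}\label{lem:convex}
For all $x,y,y'\in X$ and $0\le t\le1$,
\[
d(x,\sigma_{yy'}(t))\le(1-t)\,d(x,y)+t\,d(x,y').
\]
For every finitely supported probability measure $\nu$ on $X$ there is a $z\in X$ such that $d(x,z)\le\int d(x,y)\,d\nu(y)$ for all $x$.
\end{lem}

\begin{proof}
The point $\sigma_{yx}(t)$ is at distance $(1-t)d(x,y)$ from $x$, and at distance at most $t\,d(x,y')$ from $\sigma_{yy'}(t)$. The second assertion follows by induction on the size of the support.
\end{proof}

\section{Proof of the theorem for amenable semigroups}\label{sec:A}

As in \cite{GV12,K24}, we compose $T$ with a contraction towards a point. The new step is to divide this contraction into many small ones and to average over $S$ after each of them. The resulting means concentrate. The use of concentration to find fixed points goes back to Gromov and Milman \cite{GM83}. The variance estimate below is of martingale type, and Schneider \cite{Sc22} has proved related inequalities for products of invariant means on topological groups.

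Consider all functions $\phi:X\to\mathbb R$ that are bounded on bounded sets. By a \emph{mean} on $X$ we understand a linear functional $\Lambda$ on these functions such that, for some bounded set $B$ and all $\phi$,
\[
\inf_B\phi\le\Lambda(\phi)\le\sup_B\phi .
\]
We then say that $B$ \emph{carries} $\Lambda$. A Lipschitz map $f$ acts on means by $(f\Lambda)(\phi)=\Lambda(\phi\circ f)$. We call $\Lambda$ \emph{invariant} if $s\Lambda=\Lambda$ for all $s\in S$. Put $\Var_\Lambda\phi=\Lambda((\phi-\Lambda(\phi))^2)$ and
\[
W(\Lambda,\Lambda')=\sup_\phi|\Lambda(\phi)-\Lambda'(\phi)|,\qquad V(\Lambda)=\sup_\phi\Var_\Lambda\phi ,
\]
where the suprema are over nonexpansive $\phi$. A $c$-Lipschitz map multiplies $W$ by at most $c$, and $V$ by at most $c^2$.

Since one orbit of $S$ is bounded, so is $SB$ for every bounded $B$. We can therefore use a left invariant mean $m$ on $S$ to define
\[
(M\Lambda)(\phi)=m_s\,\Lambda(\phi\circ s).
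\]
The mean $M\Lambda$ is invariant, and it is carried by any bounded set that carries $\Lambda$ and is mapped into itself by $S$. The operator $M$ does not increase $W$.

\begin{lem}\label{lem:step}
Let $\Lambda$ be an invariant mean carried by $B$. Let $r:X\to X$ be $c$-Lipschitz, with $d(y,ry)\le b$ for $y\in B$. Then the invariant mean $\Lambda'=M(r\Lambda)$ satisfies
\[
W(\Lambda',\Lambda)\le b\qquad\text{and}\qquad V(\Lambda')\le c^2V(\Lambda)+b^2 .
\]
\end{lem}

\begin{proof}
Let $\phi$ be nonexpansive, and put $a=\Lambda(\phi)$ and $a_s=\Lambda(\phi\circ s\circ r)$. By invariance $a=\Lambda(\phi\circ s)$. Since $\phi\circ s$ is nonexpansive, it follows that $|a_s-a|\le b$ for every $s$. The first inequality follows because $\Lambda'(\phi)=m_sa_s$. The function $\phi\circ s\circ r$ is $c$-Lipschitz, so
\[
\Lambda\big((\phi\circ s\circ r-a)^2\big)=\Var_\Lambda(\phi\circ s\circ r)+(a_s-a)^2\le c^2V(\Lambda)+b^2 .
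\]
Averaging over $s$ gives $\Var_{\Lambda'}\phi\le\Lambda'((\phi-a)^2)\le c^2V(\Lambda)+b^2$.
\end{proof}

\begin{prop}\label{prop:mean}
For every $\epsilon>0$ there is an invariant mean $\Lambda$ such that $V(\Lambda)\le\epsilon$ and $W(\Lambda,T\Lambda)\le d_T+\epsilon$.
\end{prop}

\begin{proof}
Put $d'=d_T+\epsilon/2$ and choose $p$ with $d(p,Tp)\le d'$. Let $O=\{p\}\cup Sp$ and $D=\sup_{o\in O}d(p,o)$. For $R\ge0$ define
\[
B_R=\{y\in X:d(y,O)\le D+R\}.
\]
The semigroup maps $B_R$ into itself. As $T$ commutes with $S$, it moves each point of $O$ by at most $d'$, so $TB_R\subset B_{R+d'}$.

Fix $0<\eta<1$ with $2D\eta<\epsilon/2$. Let $N\ge1$ be an integer, and put
\[
\lambda=\eta/N,\qquad q=(1-\lambda)^N\le e^{-\eta},\qquad r(y)=\sigma_{py}(1-\lambda).
\]
The map $r$ is $(1-\lambda)$-Lipschitz. By Lemma \ref{lem:convex} we have $d(ry,o)\le\lambda D+(1-\lambda)d(y,o)$ for $o\in O$, so $rB_R\subset B_{(1-\lambda)R}$. Moreover
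\[
d(y,ry)=\lambda\,d(p,y)\le\lambda(2D+R)\qquad\text{for }y\in B_R .
\]

Now take $R=d'/(1-q)$, so that $qR+d'=R$, and consider the operator $\Theta=(Mr)^NT$ on means. Let $\Lambda$ be invariant and carried by $B_{qR}$. Then $T\Lambda$ is invariant and carried by $B_R$, and $(Mr)^jT\Lambda$ is invariant and carried by $B_{(1-\lambda)^jR}$. Thus $\Theta\Lambda$ is again invariant and carried by $B_{qR}$. Applying Lemma \ref{lem:step} $N$ times gives
\begin{align*}
W(\Theta\Lambda,T\Lambda)&\le\sum_{j=0}^{N-1}\lambda\big(2D+(1-\lambda)^jR\big)=2D\eta+d',\\
V(\Theta\Lambda)&\le qV(\Lambda)+\eta^2(2D+R)^2/N .
\end{align*}

Let $\Lambda_n=\Theta^nM\delta_p$, where $\delta_p$ is evaluation at $p$. Since $\Theta$ multiplies $W$ by at most $q<1$, we have $W(\Lambda_n,\Lambda_{n+1})\to0$. Hence
\[
\limsup_n W(\Lambda_n,T\Lambda_n)<d_T+\epsilon,\qquad
\limsup_n V(\Lambda_n)\le\frac{\eta^2(2D+R)^2}{N(1-q)} .
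\]
Both $R$ and $1/(1-q)$ are bounded independently of $N$. It remains to take $N$ large and then $n$ large.
\end{proof}

We can now prove Theorem \ref{thm:A}. Let $A\subset X$ be finite and nonempty, let $\epsilon>0$, and take $\Lambda$ from Proposition \ref{prop:mean}. Each mean $T^j\Lambda$ is invariant and satisfies
\[
V(T^j\Lambda)\le\epsilon,\qquad W(T^j\Lambda,T^{j+1}\Lambda)\le d_T+\epsilon .
\]
Put $\psi_j(x)=(T^j\Lambda)(d(x,\cdot))$. From $d(sx,sy)\le d(x,y)$ and $d(Tx,Ty)\le d(x,y)$ we get
\begin{equation}\label{eq:psi}
\psi_j(sx)\le\psi_j(x),\qquad\psi_{j+1}(Tx)\le\psi_j(x),
\end{equation}
with equality when the map is an isometric embedding.

The increments $\psi_{j+1}(x)-\psi_j(x)$ are at most $d_T+\epsilon$. Since $\Lambda$ is carried by a bounded set, \eqref{eq:GV} gives $\psi_j(x)/j\to d_T$. So the nonnegative numbers $d_T+\epsilon-\psi_{j+1}(x)+\psi_j(x)$ have Ces\`aro limit $\epsilon$. Summing them over $x\in A$, we find a $j$ such that
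\[
|\psi_{j+1}(x)-\psi_j(x)-d_T|\le2\epsilon|A|\qquad\text{for all }x\in A .
\]
The function $\sum_{x\in A}(d(x,\cdot)-\psi_j(x))^2$ has $T^j\Lambda$-mean at most $\epsilon|A|$. Hence there is a point $y$ with
\[
|d(x,y)-\psi_j(x)|\le\sqrt{2\epsilon|A|}\qquad\text{for all }x\in A .
\]
Together with \eqref{eq:psi}, these two estimates show that $h_y$ satisfies every inequality and equality of the theorem that involves only points of $A$, up to an error $2\epsilon|A|+2\sqrt{2\epsilon|A|}$. Since $A$ and $\epsilon$ are arbitrary, the compactness of $\overline X$ gives the required $h$. \qed

\section{Proof of Lau's conjecture}

Let $C\subset E^*$ and $S$ be as in Theorem \ref{thm:Lau}. The set $C$ is norm bounded; let $D$ be its diameter. In place of means we now use Radon probability measures on $C$ with its weak$^*$ topology. We define $W$ and $V$ by means of the functions that are both nonexpansive and weak$^*$ continuous.

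Let $\phi$ be a weak$^*$ continuous function on $C$. By joint continuity and compactness, $t\mapsto\phi\circ t$ is continuous for the supremum norm. For a measure $\Lambda$, the function $f(s)=\Lambda(\phi\circ s)$ is therefore continuous, and it satisfies
\[
|f(ts)-f(t's)|\le\|\phi\circ t-\phi\circ t'\|_\infty .
\]
So $f\in\mathrm{LUC}(S)$, and the formula $(M\Lambda)(\phi)=m_s\Lambda(\phi\circ s)$ defines an invariant Radon probability measure. Lemma \ref{lem:step} holds for weak$^*$ continuous $r$, with the same proof.

For $p\in C$ and an integer $k\ge2$, put $\lambda=1/k$ and
\[
r_p(y)=(1-\lambda)y+\lambda p,\qquad\Lambda^p_k=(Mr_p)^{k^2}M\delta_p .
\]
We start from $V(M\delta_p)\le D^2$ and apply the lemma $k^2$ times, with $c=1-\lambda$ and $b=\lambda D$. This gives
\[
V(\Lambda_k^p)\le(e^{-k}+1/k)\,D^2 .
\]
Let $\Lambda^p$ be the limit of the measures $\Lambda^p_k$ along a fixed free ultrafilter. It is invariant, and the real part of every element of $E$ has variance zero with respect to it. These functions are continuous and separate points. So the support of $\Lambda^p$ is a single point $\Pi(p)$, and this point is fixed by $S$.

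If $p$ is fixed by $S$, then all the measures above equal $\delta_p$, so $\Pi(p)=p$. Finally,
\[
W(r_p\Lambda,r_{p'}\Lambda')\le(1-\lambda)W(\Lambda,\Lambda')+\lambda\|p-p'\|,
\]
and induction gives $W(\Lambda^p_k,\Lambda^{p'}_k)\le\|p-p'\|$. Testing against unit vectors of $E$ and passing to the limit shows that $\Pi$ is nonexpansive. This proves Theorem \ref{thm:Lau}. \qed

\section{Proof of the theorem for nilpotent groups}\label{sec:B}

An average of distance functions over a F\o lner set is almost invariant up to constants, and by Lemma \ref{lem:convex} it dominates a single distance function. We shall arrange that the average almost minimizes an integral, which forces the two functions to be close.

All measures in this section are finitely supported probability measures, and $\|\cdot\|$ denotes the $\ell^1$-norm. We begin with the group theory.

\begin{lem}\label{lem:nil}
Let $\Gamma$ be a finitely generated torsion-free nilpotent group with a word length $|\cdot|$, and let $t\in\Gamma$. There are measures $\mu=\mu_R$ and $w=w_R$ on $\Gamma$ such that, as the integer $R$ tends to infinity:
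\begin{enumerate}
\item[\emph{(a)}] $\|\mu*w-w\|=O(R^{-3/2})$;
\item[\emph{(b)}] for each $s\in\Gamma$, we have $\|\mu*\delta_{gsg^{-1}}-\mu\|\to0$ uniformly over all $g=\omega t^j$ with $\omega\in\supp w$ and $0\le j\le R$;
\item[\emph{(c)}] $|t^{-j}\omega t^j|=o(R)$ uniformly over $\omega\in\supp w\cup\supp(\mu*w)$ and $0\le j\le R$.
\end{enumerate}
\end{lem}

\begin{proof}
We may assume that $\Gamma$ is nontrivial. By Malcev's theorem it is a lattice in a simply connected nilpotent Lie group \cite[Ch.~II]{Ra72}. We identify this group with its Lie algebra $\mathfrak n$, equipped with the Baker--Campbell--Hausdorff product $x\cdot y$. Then $x^j=jx$ and $x\cdot y\cdot x^{-1}=e^{\mathrm{ad}\,x}y$.

Write $\mathfrak n=\mathfrak v_1\oplus\dots\oplus\mathfrak v_c$, where $\mathfrak v_i\oplus\dots\oplus\mathfrak v_c$ is the $i$th term of the lower central series. Fix a Euclidean norm $\|\cdot\|_2$ on each summand and put
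\[
|x|_R^2=\sum_iR^{-2i}\|x_i\|_2^2 .
\]
Guivarc'h's estimate \cite{Gu73} states that $|x|\le C(1+\max_i\|x_i\|_2^{1/i})$ for $x\in\Gamma$. In particular,
\begin{equation}\label{eq:box}
|x|\le C(1+\theta^{1/c}R)\qquad\text{if }x\in\Gamma\text{ and }|x|_R\le\theta\le1 .
\end{equation}
Here and below, $C$ denotes constants that do not depend on $R\ge1$.

Since $[\mathfrak v_i,\mathfrak v_j]\subset\bigoplus_{k\ge i+j}\mathfrak v_k$, we have $|[x,y]|_R\le C|x|_R|y|_R$. The product is a fixed finite sum of iterated brackets. So on an $|\cdot|_R$-ball of any fixed radius, the product and its first two derivatives are bounded uniformly in $R$. On such a ball,
\[
|x\cdot y-x|_R+|y\cdot x-x|_R+|x\cdot y\cdot x^{-1}|_R\le C|y|_R,\qquad|x^{-1}\cdot y|_R\le C|y-x|_R .
\]

For $0<\rho\le1$, let $n(\rho)$ be the number of $x\in\Gamma$ with $|x|_R\le\rho$, and define $n(2\rho)$ likewise. The ball of radius $2\rho$ can be divided into a bounded number of pieces, each so small that $|x^{-1}\cdot y|_R\le\rho/2$ for any two of its points. Each piece contains at most $n(\rho/2)$ points of $\Gamma$. Therefore $n(2\rho)\le Cn(\rho/2)$.

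Fix a smooth function $\varphi:[0,\infty)\to[0,1]$ that equals $1$ on $[0,1/2]$ and $0$ on $[1,\infty)$. Put $\varphi_\rho(x)=\varphi(|x|_R/\rho)$, and let $\nu_\rho$ be the measure on $\Gamma$ proportional to $\varphi_\rho$. It is symmetric. The first two derivatives of $\varphi_\rho$ are bounded by $C/\rho$ and $C/\rho^2$.

Let $\xi\in\Gamma$ with $|\xi|_R/\rho$ sufficiently small. The left and right translates of $\varphi_\rho$ by $\xi^{\pm1}$ vanish outside the ball of radius $2\rho$. On that ball, Taylor's formula along the curves $\theta\mapsto x\cdot(\theta\xi)$ and $\theta\mapsto(\theta\xi)\cdot x$ gives
\[
|\varphi_\rho(x\cdot\xi^{-1})-\varphi_\rho(x)|\le\frac{C|\xi|_R}{\rho},\qquad
|\varphi_\rho(\xi\cdot x)+\varphi_\rho(\xi^{-1}\cdot x)-2\varphi_\rho(x)|\le\frac{C|\xi|_R^2}{\rho^2}.
\]
Summing over $\Gamma$ and dividing by $\sum_\Gamma\varphi_\rho\ge n(\rho/2)$, we obtain
\begin{equation}\label{eq:smooth}
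\|\nu_\rho*\delta_\xi-\nu_\rho\|\le\frac{C|\xi|_R}{\rho},\qquad
\|\delta_\xi*\nu_\rho+\delta_{\xi^{-1}}*\nu_\rho-2\nu_\rho\|\le\frac{C|\xi|_R^2}{\rho^2}.
\end{equation}

Take $w=\nu_{R^{-1/8}}$ and $\mu=\nu_{R^{-7/8}}$. Then (a) follows from the symmetry of $\mu$ and the second inequality in \eqref{eq:smooth}. For $0\le j\le R$ we have $|t^j|_R=j|t|_R\le C$. So in (b) we have $|g|_R\le C$ and $|gsg^{-1}|_R=O(1/R)$, and the first inequality in \eqref{eq:smooth} gives the bound $O(R^{-1/8})$. In (c) we have $|t^{-j}\omega t^j|_R=O(R^{-1/8})$, and \eqref{eq:box} applies.
\end{proof}

We turn to Theorem \ref{thm:B}. Let $F\subset G$ and $A\subset X$ be finite sets with $x_0\in A$, and let $\epsilon>0$. It suffices to find $h\in\overline X$ such that
\begin{equation}\label{eq:goal}
|h(sa)-h(sx_0)-h(a)|\le\epsilon\quad(s\in F,\ a\in A),\qquad h(Tx_0)\le-\tau_T+\epsilon .
\end{equation}
Indeed, compactness then gives an $h$ that satisfies \eqref{eq:fixed} and $h(Tx_0)\le-\tau_T$. The remark after \eqref{eq:fixed}, together with \eqref{eq:GV}, shows that $h(Tx_0)=-d_T$.

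We may replace $G$ by the subgroup generated by $F$ and $T$, and $K$ by its intersection with this subgroup. The torsion elements of $G/K$ then form a finite normal subgroup. After enlarging $K$ by a finite index, we may assume that $\Gamma=G/K$ is torsion-free. Write $\bar g$ for the image of $g$ in $\Gamma$. Since $K$ has bounded orbits, for each $a\in X$ we have
\begin{equation}\label{eq:orbit}
d(a,ga)\le C_a(1+|\bar g|)\qquad\text{for all }g\in G .
\end{equation}
Take $\mu$ and $w$ from Lemma \ref{lem:nil} with $t=\bar T$. In what follows $R\to\infty$, while $A$ and $F$ are fixed.

\emph{The integral to be minimized.} Put $A'=A\cup FA$ and $p=T^Rx_0$, and define a measure on $X$ by
\[
\alpha=\frac23\,\delta_p+\frac1{3R|A'|}\sum_{j=0}^{R-1}\sum_{a\in A'}\delta_{T^ja}.
\]
For a measure $v$ on $G$, let $v*\alpha$ be the image of $v\times\alpha$ under the action, and put
\[
I(v)=\inf_{y\in X}\int d(x,y)\,d(v*\alpha)(x).
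\]
Let $\Omega\subset G$ be the preimage of $\supp w\cup\supp(\mu*w)$. By \eqref{eq:orbit} and part (c) of the lemma,
\[
L:=\sup\{d(\omega x,x):\omega\in\Omega,\ x\in\supp\alpha\}=o(R).
\]
For $\omega$ and $x$ as here, $|d(\omega x,y)-d(x,y)|\le L$ for all $y$. So any two measures $v,v'$ supported in $\Omega$ satisfy
\begin{equation}\label{eq:I}
|I(v)-I(v')|\le L\,\|v-v'\| .
\end{equation}

\emph{Lifting the measures.} A \emph{lift} of a measure on $\Gamma$ is a measure on $G$ that projects to it. By \eqref{eq:I}, the function $I$ is bounded on the lifts of $w$. Choose a lift $\tilde w$ at which it is within $1/R$ of its supremum over these lifts.

Next we choose a lift $\tilde\mu$ of $\mu$ such that
\begin{equation}\label{eq:lift}
\|\tilde\mu*\delta_{gsg^{-1}}-\tilde\mu\|=o(1)
\end{equation}
uniformly over $s\in F$ and $g=\omega T^j$ with $\omega\in\supp\tilde w$ and $0\le j<R$. To do so, fix a section $\gamma\mapsto\hat\gamma$ of $G\to\Gamma$ and put $\tilde\mu=\sum_\gamma\mu(\gamma)\,\kappa*\delta_{\hat\gamma}$, where $\kappa$ is a measure on $K$. For $\gamma\in\supp\mu$ and each of the finitely many elements $\xi=gsg^{-1}$, write $\hat\gamma\xi=k\,\widehat{\gamma\bar\xi}$ with $k\in K$. Since $K$ is amenable, we can choose $\kappa$ with $\|\kappa*\delta_k-\kappa\|\le1/R$ for all these $k$. Then
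\[
\|\tilde\mu*\delta_\xi-\tilde\mu\|\le\|\mu*\delta_{\bar\xi}-\mu\|+1/R ,
\]
and \eqref{eq:lift} follows from part (b) of the lemma.

The measure $\tilde\mu*\tilde w$ is a lift of $\mu*w$. Adjusting its mass in each coset of $K$, we see that it is within $\|\mu*w-w\|$ of a lift of $w$. Part (a) of the lemma, \eqref{eq:I} and the choice of $\tilde w$ now give
\[
I(\tilde\mu*\tilde w)\le I(\tilde w)+o(1).
\]

\emph{Choice of a point.} Let $y$ attain the infimum $I(\tilde\mu*\tilde w)$ to within $1/R$, and put
\[
u(x)=\int d(\gamma x,y)\,d\tilde\mu(\gamma)=\int d(x,\gamma^{-1}y)\,d\tilde\mu(\gamma).
\]
By Lemma \ref{lem:convex} there is a point $z$ such that $f:=d(\cdot,z)\le u$ everywhere. With $\beta=\tilde w*\alpha$, we have
\begin{equation}\label{eq:squeeze}
I(\tilde w)\le\int f\,d\beta\le\int u\,d\beta\le I(\tilde w)+o(1).
\end{equation}
Let $g=\omega T^j$ be random, where $\omega$ has law $\tilde w$ and $j$ is independent of $\omega$ and uniform in $\{0,\dots,R-1\}$. Consider the random metric functional $h=h_{g^{-1}z}$, that is,
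\[
h(x)=f(gx)-f(gx_0).
\]

\emph{Almost invariance.} Since $u-f\ge0$, it follows from \eqref{eq:squeeze} that $\mathbb E\,|u(ga)-f(ga)|=o(1)$ for every $a\in A'$.

Now let $a\in A$ and $s\in F$. The function $\gamma\mapsto d(\gamma a,y)-d(\gamma x_0,y)$ on $G$ is bounded by $d(a,x_0)$. Its integral against $\tilde\mu*\delta_g$ is $u(ga)-u(gx_0)$, and its integral against $\tilde\mu*\delta_{gs}$ is $u(gsa)-u(gsx_0)$. Since $\tilde\mu*\delta_{gs}=\tilde\mu*\delta_{gsg^{-1}}*\delta_g$, the two integrals differ by $o(1)$, by \eqref{eq:lift}. Replacing $u$ by $f$ at the four points involved, we get
\begin{equation}\label{eq:inv}
\mathbb E\,|h(sa)-h(sx_0)-h(a)|=o(1).
\end{equation}

\emph{The value at $Tx_0$.} Put $\Delta=d(z,p)$. By \eqref{eq:squeeze} and the definition of $I(\tilde w)$,
\[
\int\big(f(x)-d(x,p)\big)\,d\beta(x)\le o(1).
\]
The integrand is at least $-\Delta$ everywhere. It is at least $\Delta-2L$ at the points $\omega p$, which have total mass at least $2/3$. Hence $\frac23(\Delta-2L)-\frac13\Delta\le o(1)$, and so $\Delta=o(R)$. The average over $j$ telescopes, which gives
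\begin{equation}\label{eq:slope}
\mathbb E\,h(Tx_0)=\frac1R\,\mathbb E\big(f(\omega p)-f(\omega x_0)\big)\le\frac{2L+2\Delta-d(x_0,T^Rx_0)}{R}=-\tau_T+o(1).
\end{equation}

By \eqref{eq:inv}, the first condition in \eqref{eq:goal} holds with probability tending to $1$. Since $|h(Tx_0)|\le d(x_0,Tx_0)$, the estimate \eqref{eq:slope} remains valid after conditioning on this event. So for large $R$ some value of $g$ satisfies both conditions in \eqref{eq:goal}. This proves Theorem \ref{thm:B}. \qed

\section{The range of the theorems}

\begin{proof}[Proof of Theorem \ref{thm:C}(a)]
Let $G$ be any group. It acts on $U=[0,1]^G$ by $(\gamma u)(k)=u(\gamma^{-1}k)$, and diagonally on $Z=G\times U$. Define the distance between distinct points of $Z$ by
\[
d((g,u),(k,v))=2+u(k)+v(g).
\]
These values lie in $[2,4]$, so this is a metric, and it is $G$-invariant. Let $X$ be the set of finitely supported probability measures on $Z$ with the Kantorovich distance. This is a bounded convex subset of the Lipschitz-free space of $Z$, and $G$ acts on it by affine isometries. For $a=(g,u)\in Z$ and $\nu\in X$,
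\[
d(\delta_a,\nu)=2+\int u(k)\,d\nu(k,v)+\int v(g)\,d\nu(k,v)-(2+2u(g))\,\nu(a).
\]

Suppose that $G$ fixes $h\in\overline X$. As $h$ is bounded, the homomorphism in \eqref{eq:fixed} vanishes, so $h$ is a $G$-invariant function. Write $h$ as a limit of functions $h_\nu$ along an ultrafilter on $X$. Taking the limit in the last formula gives
\[
h(\delta_{(g,u)})=m(u)+b(g)-(2+2u(g))\,\theta(g,u).
\]
Here $m$ is a mean on $\ell^\infty(G)$, $b$ is a function on $G$, and $\theta(a)=\lim\nu(a)$. Since $\sum_a\theta(a)\le1$, the function $\theta$ has countable support.

Fix $\gamma\in G$ and compare the points $(e,u)$ and $(\gamma,\gamma u)$. We find that
\[
m(\gamma u)+b(\gamma)=m(u)+b(e)
\]
for all but countably many $u\in U$. By continuity in the supremum norm, this holds for all $u\in U$. Taking $u=0$ gives $b(\gamma)=b(e)$. So $m$ is invariant and $G$ is amenable.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:C}(b)]
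Say that a group has property (P) if the conclusion of Theorem \ref{thm:B} holds for all its actions as in the statement. By that theorem, finite-by-nilpotent groups have (P). We prove the converse.

Property (P) clearly passes to quotients. It also passes to a normal subgroup $H$ of finite index. To see this, let $g_1=e,g_2,\dots,g_n$ be coset representatives. An action of $H$ on $Y$ induces an action of $G$ on $Y^n$, in which $G$ permutes the factors transitively and $k\in H$ acts on the $i$th factor as $g_i^{-1}kg_i$. Give $Y^n$ the $\ell^1$-metric and the product bicombing. Its metric functionals are the sums $\sum_ih_i(y_i)$ with $h_i\in\overline Y$. If such a sum is fixed by $H$, then so is each term. The minimal displacement of $T\in H$ is the sum of its minimal displacements on the factors, and no $h_i$ can decrease by more than the corresponding one. Hence (P) for $G$ gives the required functional $h_1$ on $Y$.

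Let $G$ have (P). By part (a) it is amenable. So in the linear case it is virtually solvable as well, by the Tits alternative \cite{Ti72}.

Suppose that $G$ is not virtually nilpotent. We use a theorem of Groves, in the form proved in \cite[Sections 4 and 5]{Br07}: a finitely generated solvable group that is not virtually nilpotent has a virtually metabelian quotient that is not virtually nilpotent, and a finitely generated metabelian group that is not virtually nilpotent has a quotient, still not virtually nilpotent, that consists of affine maps $z\mapsto az+b$ of a field. We thus obtain a finitely generated group $H$ of such maps that has (P) and is not virtually nilpotent.

The group $H$ has no common fixed point in the field, since otherwise it would be abelian. It contains an element $T$ whose multiplier $a$ is not a root of unity, since otherwise it would be virtually abelian. We may take the field to be finitely generated. By \cite[Lemma 4.1]{Ti72}, it then embeds in a local field $\mathbb K$ in which $|a|\ne1$. Replacing $T$ by its inverse if necessary, we assume $|a|<1$. In the archimedean case we take $\mathbb K=\mathbb C$.

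Now $H$ acts on hyperbolic $3$-space or on the Bruhat--Tits tree of $\mathbb K$. This is a proper CAT(0)-space whose metric compactification is obtained by adding $\mathbb K\cup\{\infty\}$. We have $d_T>0$, and $T$ has exactly two fixed points in the compactification: an attracting one in $\mathbb K$ and the repelling point $\infty$. Only $\infty$ is fixed by $H$, and its Busemann function satisfies $h(Tx)=h(x)+d_T$. This contradicts (P).

So $G$ has a torsion-free nilpotent normal subgroup $H$ of finite index $n$. Let $\chi:H\to\mathbb R$ be a homomorphism, viewed as an action by translations, and consider the induced action of $G$ on Euclidean $\mathbb R^n$. Its linear part permutes the coordinates transitively. So it descends to the Euclidean space $\mathbb R^n/\mathbb R(1,\dots,1)$, where the linear part fixes no nonzero vector. There is thus no fixed point on the sphere at infinity, and by (P) there is one in the space itself.

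An element $k\in H$ acts on the quotient as the translation by $(\chi(g_i^{-1}kg_i))_i$, which must therefore be trivial. This means that $\chi$ is invariant under conjugation by $G$. Consequently $G$ acts trivially on $(H/[H,H])\otimes\mathbb R$. It then acts trivially on all the lower central quotients of $H$ tensored with $\mathbb R$, since these are equivariant quotients of tensor powers of that space.

Let $H_i$ be the group of elements of $H$ that have a positive power in the $i$th term of its lower central series. Then $H_1=H$, $H_{c+1}=1$ for some $c$, and $H_i/H_{i+1}$ embeds in the $i$th of the vector spaces just considered. Thus $[G,H_i]\subset H_{i+1}$. So the $c$th term of the upper central series of $G$ contains $H$, and hence has finite index. By Baer's theorem \cite[14.5.1]{Ro96}, the $(c+1)$st term of the lower central series of $G$ is finite.
\end{proof}

\section{Commuting maps without approximate fixed points}

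We prove Proposition \ref{prop:example}. First we construct convex sets $C_n$ of diameter at most $1$ in Banach spaces $E_n$, with $0\in C_n$, and isometric embeddings $P_n,Q_n:C_n\to C_{n+1}$ such that
\[
P_{n+1}Q_n=Q_{n+1}P_n\qquad\text{and}\qquad\|P_nx-Q_nx\|=1\quad\text{for all }x\in C_n .
\]
Start with $C_0=\{0\}$, $C_1=[0,1]$, $P_00=0$ and $Q_00=1$.

Given $P_n$ and $Q_n$, take two copies of $C_{n+1}$, with points denoted $x'$ and $x''$. Glue them by identifying $(Q_nz)'$ with $(P_nz)''$ for all $z\in C_n$. Both copies embed isometrically in the glued space, and the distance between points of different copies is
\[
d(x',y'')=\inf_{z\in C_n}\big(\|x-Q_nz\|+\|P_nz-y\|\big).
\]
Points at distance zero are identified. The triangle inequality gives
\[
d(x',x'')\ge\inf_z\|Q_nz-P_nz\|=1 .
\]
Replace $d$ by $\min(d,1)$, which does not change the metric on either copy. Embed the resulting space isometrically in a Banach space $E_{n+2}$, with some point going to $0$, and let $C_{n+2}$ be its convex hull. The maps $P_{n+1}x=x'$ and $Q_{n+1}x=x''$ have the required properties.

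Let $E$ be the space of bounded sequences $(x_n)$ with $x_n\in E_n$, modulo the null sequences. Its norm is $\limsup_n\|x_n\|$. The image of $\prod_nC_n$ in $E$ is bounded and convex. On this image define
\[
P(x_0,x_1,\dots)=(0,P_0x_0,P_1x_1,\dots),\qquad Q(x_0,x_1,\dots)=(0,Q_0x_0,Q_1x_1,\dots).
\]
These maps are well defined and isometric, they commute, and $\|Px-Qx\|=1$ for every $x$. Their continuous extensions to the closure $C$ have the same properties. \qed

\end{document}
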